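\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,body={160mm,235mm},centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\sk}{\mathfrak s}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Sub-Coulomb mean-field limit on arbitrary time intervals]{Three dimensional Newtonian particles with sub-Coulomb interaction kernel: propagation of chaos on arbitrary time intervals, without noise or cut-off}
\author{Claude}
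\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three dimensional Vlasov equation from Newton's equations for $N$ independently sampled point particles, when the pair force is a gradient which blows up like $|x|^{-\alpha}$ for some $\alpha<2$. The force may have either sign and there is neither noise nor cut-off. The limit holds, with an algebraic rate, on any time interval on which the Vlasov equation has a compactly supported solution. For such forces this answers a question raised by Nam and Nguyen. We also show that the law of the whole $N$-particle system stays close in total variation to that of a Hamiltonian system without close encounters. It is this property which allows a short time analysis to be iterated.
\end{abstract}
\maketitle

\section{Introduction and main result}

\subsection{Framework}
Let $T>0$ and let $f_0$ be a probability density on $\R^6$. We study the particle system
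\begin{equation}\label{main}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad 1\le i\le N,
\end{equation}
where the initial values of $z_i=(x_i,v_i)\in\R^3\times\R^3$ are independent with density $f_0$. The force is $K=-\nabla W$, with $W$ even and $C^3$ away from the origin. We assume that, for some $\alpha<2$,
\begin{equation}\label{hypK}\tag{\textbf K}
|\nabla^jW(x)|\le C|x|^{1-\alpha-j}\quad(|x|\le1,\ 0\le j\le3),\qquad |\nabla^jW(x)|\le C\quad(|x|\ge1,\ 1\le j\le 3).
\end{equation}
The model case is $K(x)=\pm x/|x|^{\alpha+1}$, and $\alpha=2$ would be the Coulomb or Newton force. One expects the particles to become independent as $N\to\infty$, with a common law solving the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E(t,x)=\int K(x-x')f_t(x',v')\,dx'dv'.
\end{equation}
More precisely, $z_i$ should stay close to the characteristic $Y_i=(y_i,\dot y_i)$ given by $\ddot y_i=E(t,y_i)$, $Y_i(0)=z_i(0)$. Our aim is to prove this for all $\alpha<2$, with no smallness condition on $T$ or $f_0$.

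\medskip
\noindent\textbf{Regular and truncated kernels.} For Lipschitz forces the result is due to Braun and Hepp \cite{BH} and Dobrushin \cite{Do}. Jabin and Wang \cite{JW} extended it to bounded forces. Many works on stronger singularities truncate the force below a distance which vanishes with $N$, see Boers and Pickl \cite{BP}, Lazarovici and Pickl \cite{LP}, and Gra\ss{} \cite{Gr}. For the Coulomb force, Feistl-Held and Pickl \cite{FP} reach truncation distances $N^{-5/12+\varepsilon}$.

\medskip
\noindent\textbf{Singular kernels without cut-off.} Hauray and Jabin \cite{HJ} treated $\alpha<1$. The modulated energy method \cite{Se} covers repulsive Coulomb and Riesz forces, but for monokinetic data. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} applies to locally square integrable forces, that is to $\alpha<3/2$. Duerinckx and Jabin \cite{DJ} pushed it to $\alpha<3/2+(19-\sqrt{265})/16\approx1.67$, and also obtained the Coulomb case in the plane. Nam and Nguyen \cite{NN} then reached every $\alpha<2$ on arbitrary time intervals, provided that a vanishing Brownian force is added to \eqref{main}. They point out the removal of this noise in dimension three as an open question.

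For $\alpha=2$, He and Lin \cite{HL1,HL2} recently proved the deterministic limit for both signs, on a short interval $[0,T_0(f_0)]$. By scaling, this covers a prescribed interval when the datum is dilute enough. Their argument uses the independence of the particles at time zero and is not iterated in time.

\medskip
\noindent\textbf{Close encounters and long times.} Let us give some heuristics. Two particles passing at distance $r$ with relative speed of order one exchange a momentum $N^{-1}r^{1-\alpha}$. Such an encounter amplifies perturbations by a factor $N^{-1}r^{-\alpha}$. Since distances of order $1/N$ do occur, the flow is far from Lipschitz when $\alpha>1$, and the joint law of several encounters has to be controlled. On long intervals a further difficulty appears: the field $E$ may refocus two particles which have already met, so that a second encounter need not be unlikely.

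We avoid refocusing by restarting the analysis at very close times. The reason why this is possible is that the squares of the momenta exchanged at distances below $r$, summed over the \emph{whole} system, are of order
\begin{equation}\label{heur}
N^2\int_0^r\big(N^{-1}b^{1-\alpha}\big)^2\,b\,db\approx r^{4-2\alpha}.
\end{equation}
This is small exactly when $\alpha<2$. Close encounters should then hardly affect the $N$-particle law, although they modify individual trajectories in a very unstable way.

\medskip
\noindent\textbf{Organization of the paper.} The theorem is stated in Section \ref{sec_results}. In Section \ref{sec_strategy} it is reduced to two propositions. Section \ref{sec_tools} contains deterministic estimates on close encounters, and Section \ref{sec_proof} the probabilistic part of the proof. The auxiliary dynamics used for comparison is studied in the Appendix.

\subsection{Main results}\label{sec_results}
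Given $\eta\in(0,1)$, we make the following assumption, which is of the same type as in \cite{NN}.

\medskip
\noindent\textbf{Assumption (F).} The function $f_0^\eta$ is Lipschitz, and \eqref{vlasov} has a bounded solution on $[0,T]$ with datum $f_0$ which is supported in a fixed ball $\{|z|\le U-2\}$.

\medskip
As $\nabla K$ is locally integrable, $E$ is then bounded and Lipschitz in $x$, and $f$ is transported by the characteristics. Let $F^N_t$ be the density of $(z_1,\dots,z_N)(t)$ on the event that \eqref{main} has a collision-free solution up to time $t$, and let $F^{N,j}_t$ be its $j$-particle marginal.

\begin{thm}\label{THM}
Let $\alpha<2$. There exist $\eta,\kappa>0$, depending only on $\alpha$, such that under \eqref{hypK} and {\rm\textbf{(F)}} the following holds for all large $N$.
\begin{itemize}
\item[(i)] With probability at least $1-N^{-\kappa}$, the system \eqref{main} has a collision-free solution on $[0,T]$, and
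\[
\max_{1\le i\le N}\ \sup_{t\le T}|z_i(t)-Y_i(t)|\le N^{-\kappa}.
\]
\item[(ii)] For every fixed $j$, \ $\sup_{t\le T}\|F_t^{N,j}-f_t^{\otimes j}\|_{L^1}\le C_jN^{-\kappa}$.
\item[(iii)] If $G_t$ is the $N$-particle density of the reference dynamics \eqref{Href} below, then
\[
\sup_{t\le T}\|F^N_t-G_t\|_{L^1(\R^{6N})}\le N^{-\kappa}.
\]
\end{itemize}
\end{thm}

\begin{rem}[About the assumptions]
The condition on $f_0$ holds for every $\eta$ for the usual bump functions, such as $c\exp(-1/(1-|z|^2))\ind_{|z|<1}$. For the model kernels, the classical theory \cite{LiP,Pf} provides compactly supported solutions for every $T$. Unlike \cite{NN}, which only needs a pointwise bound on an odd kernel, we use a potential and bounds on two derivatives of the force.
\end{rem}

\begin{rem}[About the Coulomb case]
The endpoint $\alpha=2$ is not covered, and to our knowledge it remains open for long times. The integral in \eqref{heur} then diverges logarithmically, and we do not expect (iii) to hold.
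\end{rem}

\subsection{Strategy of proof}\label{sec_strategy}
Since $\alpha$ may be increased, we assume that $\gamma:=2-\alpha\le1/4$. We fix the constants
\[
\kappa=10^{-4}\gamma,\qquad a=120/\kappa,\qquad k=\lceil(2a+20)/\kappa\rceil,\qquad\eta=\kappa/(2a+50),
\]
and the scales
\begin{equation}\label{scales}\tag{\textbf S}
\begin{gathered}
L=N^\kappa,\qquad\tau=T/\lceil L^{100}\rceil,\qquad\rho=LN^{-1/2},\qquad R=L\rho,\\
\vartheta=L^{-3},\qquad\Theta=L^{25},\qquad\delta=N^{-\gamma/5}=L^{-2000}.
\end{gathered}
\end{equation}
Let $\psi$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. From now on we replace $W$ by $W(x)(1-\psi(N^2|x|))$ in the particle system, while $E$ and $f$ are unchanged. Condition \eqref{hypK} holds uniformly in $N$, and the flow $\Phi_t$ of \eqref{main} is now globally defined. We will see that, with high probability, no particle ever feels this modification.

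The close encounters are isolated in the velocity dependent potential
\[
W^{\rm s}(z)=W(x)\,\psi\big(|x|\,|z|/R\big),\qquad z=(x,v).
\]
The \emph{reference dynamics} is the flow of the Hamiltonian
\begin{equation}\label{Href}
\frac12\sum_i|v_i|^2+\frac1N\sum_{i<j}(W-W^{\rm s})(z_i-z_j),
\end{equation}
and $G_t$ is the image of $f_0^{\otimes N}$ by this flow. It is stable, and it can be compared with the characteristics in the manner of \cite{BP,LP}. This yields the next statement, proved in the Appendix. We denote by $\mathsf P$ the projection of $\R^3$ onto the centered ball of radius $N^{-1/2}\log N$.

\begin{prop}[The reference dynamics]\label{PROP_REF}
Let $\cN$ be a deterministic family of $N^{O(1)}$ couples $(t_0,c)$, where $t_0\in[0,T-\tau]$ and $c:[0,\tau]\to\R^3$ satisfies $|c|,|\dot c|\le U$. There are compactly supported functions $0\le g_t\le G_t$, transported by the reference flow, with $\sqrt{g_t}$ Lipschitz, and with the following properties for $t\le T$.
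\begin{itemize}
\item[(a)] One has $\int g_t\ge1-1/N$ and $|\nabla_{z_i}\sqrt{g_t}|\lesssim L\sqrt{g_t}+\varrho_t$, where $\varrho_t$ vanishes outside $\supp g_t$ and $\|\varrho_t\|_{L^2}\le N^{-a-20}$.
\item[(b)] On the set of points at distance $O(\rho)$ from $\supp g_t$, one has $|\nabla_{z_i}\log G_t|\lesssim L$. The part of this set where $n$ given particles lie in given balls of radius $O(\rho)$ has $G_t$-measure $\lesssim\rho^{6n}$.
\item[(c)] For fixed $n$, the $n$-particle marginals of $g_t$ are bounded uniformly in $N$, and their $L^1$ distance to $f_t^{\otimes n}$ is $\lesssim N^{-1/5}$.
\item[(d)] For each $Z\in\supp g_{t_0}$ there are characteristics $Y_m=(y_m,\dot y_m)$ issued from $\supp f_0$ such that $\max_m|z_m-Y_m(t_0)|\le\rho$ and, for all $(t_0,c)\in\cN$ and $s\le\tau$,
\[
\bigg|\sum_{m=1}^N\mathsf P\Big(\frac1N\int_0^sK\big(c(s')-y_m(t_0+s')\big)ds'\Big)-\int_0^sE(t_0+s',c(s'))\,ds'\bigg|\le\frac\rho4 .
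\]
\end{itemize}
\end{prop}

The family $\cN$ is chosen in Section \ref{sec_tame}. Our main task is to prove that, during a time $\tau$, the true flow transports $g$ up to an error much smaller than $\tau$.

\begin{prop}[One time step]\label{PROP_STEP}
For $t_0\in\tau\mathbb N\cap[0,T)$ and $t\in[0,\tau]$,
\begin{equation}\label{step}
\|g_{t_0}\circ\Phi_{-t}-g_{t_0+t}\|_{L^1}\lesssim\tau L^{-15}.
\end{equation}
Moreover, outside a set of initial points of $g_{t_0}$-measure $\lesssim\tau L^{-15}$, the trajectories of $\Phi$ satisfy, for $t\le\tau$ and $i\neq j$,
\begin{equation}\label{stepgood}
|x_i(t)-x_j(t)|\ge N^{-3/2},\qquad\Big|v_i(t)-v_i(0)-\int_0^tE(t_0+s,x_i(s))\,ds\Big|\lesssim\delta .
\end{equation}
\end{prop}

As $\Phi_t$ acts isometrically on $L^1$, the errors of the successive steps simply add up. To prove \eqref{step}, we integrate by parts in a Poisson bracket. This replaces the singular force by the potential $W^{\rm s}$, at the price of one derivative of the true flow. We then need the first moment of this derivative, and hence the joint law of a bounded number of encounters.

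To estimate this law, we use as coordinates the relative positions along a forest of encounters, each taken at its own time. Once a relative position is prescribed, the corresponding encounter only enters the linearized equations and their Jacobian through a first moment in time. Both devices appear in He and Lin \cite{HL1,HL2}, although we use none of their results. Here we prescribe the relative positions of \emph{all} the close encounters in the system. The particles which are not being measured then respond in a stable way, however large the derivative of the flow may be.

\subsection{Notations}
Throughout, $N$ is large. We write $A\lesssim B$ or $A=O(B)$ when $A\le CB$, with $C$ independent of $N$ and $t_0$. The constant may depend on $W,f,T$ and on the size of the bounded sets of particles under consideration. Distances between configurations $Z=(z_1,\dots,z_N)$ are taken in the norm $\max_i|z_i|$. A \emph{pair} $e=\{l,m\}$ consists of two distinct labels. For $l<m$ we set $x_e=x_l-x_m$, and similarly for other vectors. Pairs are viewed as edges of graphs on $\{1,\dots,N\}$.

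\section{Close encounters and associated tools}\label{sec_tools}

Until Section \ref{sec_end}, $t_0$ is fixed and time is counted from $t_0$. In particular $E(s,\cdot)$ stands for $E(t_0+s,\cdot)$. We write $g=g_{t_0}$ and $G=G_{t_0}$.

\subsection{Histories and weights}
The \emph{history} of a configuration $Z(0)$ is given by $\Phi_sZ(0)$ for $s\ge0$, and by free motion for $s\in[-\tau,0]$. The free part ensures that pairs which are close at time $0$ have a large weight. Given a \emph{horizon} $t\in[-\tau,\tau]$, time integrals are taken over $[-\tau,t]$ unless otherwise indicated. For a pair $e$ we set
\[
r_e(s)=|x_e(s)|\vee N^{-2},\qquad\nu_e(ds)=\frac{ds}{Nr_e(s)^3},\qquad w_e=\int\nu_e,\qquad q_e=\frac1{\sqrt N}\int\frac{ds}{r_e(s)^2}.
\]
We also put $h_e(s)=C_0N^{-1}r_e(s)^{-1-\alpha}\ind_{s>0}$, where $C_0$ is such that $|\nabla K(x_e)|\le Nh_e$ for $s>0$ and $|x_e|\le4U$.

Suppose that $t\ge0$ and that $|z_l(s)|\le2U$ for all $l,s$. If $r_e(s)\le\tau$, then $r_e$ is comparable to $r_e(s)$ on a subinterval of $[-\tau,t]$ which contains $s$ and has length of order $r_e(s)$. Therefore
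\begin{equation}\label{local}
\big(|s-u|+r_e(s)\big)^j\lesssim Nr_e(s)^2\int|s'-u|^j\nu_e(ds')\qquad(r_e(s)\le\tau,\ u\in\R,\ j=0,1,2).
\end{equation}
In particular,
\begin{equation}\label{dist}
r_e(s)\gtrsim\tau\wedge(Nw_e)^{-1/2}.
\end{equation}
We also have $\int h_e\lesssim w_e$. Splitting according to whether $r_e\le N^{-1/4}$ or not, we get
\begin{equation}\label{gain}
\int\sigma h_e\,ds\lesssim N^{-\gamma/4}\int\sigma\,\nu_e+N^{-1/4}\qquad\text{for any function }0\le\sigma\le1 .
\end{equation}

\subsection{Tame systems}\label{sec_tame}
A \emph{timed forest} on a set $A$ of labels is a forest $\cT$ with vertex set $A$, whose trees have bounded size, together with a time $t_b\in[-\tau,t]$ for each of its edges $b$. These edges are called \emph{branches}. A pair $e$ is \emph{internal} if both ends lie in the same tree. Its \emph{path} is then the set of branches joining its ends, and
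\[
\sigma_e(s)=\max\{|s-t_b|:\ b\text{ in the path of }e\}.
\]
For any Lipschitz functions $u_l:[-\tau,t]\to\R^3$, summing along the path gives
\begin{equation}\label{lock}
|u_e(s)|\lesssim\sum_b|u_b(t_b)|+\sigma_e(s)\sum_l\|\dot u_l\|_\infty,
\end{equation}
where both sums run over the tree of $e$. The trajectories of $A$ are \emph{tame} for the timed forest if
\begin{equation}\label{tame}\tag{\textbf T}
\int\sigma_e\,\nu_e\le L\Theta\ \text{ for internal pairs},\qquad w_e\le5\vartheta\ \text{ for the other pairs of }A.
\end{equation}
This property persists if $t$ is decreased and each $t_b$ is replaced by $t_b\wedge t$. All the consequences drawn below remain valid if the two bounds in \eqref{tame} are doubled.

For tame trajectories with $t\ge0$ and $|z_l|\le2U$, we have
\begin{equation}\label{tame1}
\begin{aligned}
&r_e\gtrsim(NL\Theta)^{-1},\quad\frac{\sigma_e}{r_e}\lesssim\frac{L^{-36}}\rho,\quad\int\sigma_eh_e+\frac1N\int|K(x_e)|\lesssim\delta&&\text{if $e$ is internal,}\\
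&r_e\gtrsim L^{1/2}\rho&&\text{otherwise.}
\end{aligned}
\end{equation}
Indeed, \eqref{local} gives $\sigma_e+r_e\lesssim NL\Theta r_e^2$ when $r_e\le\tau$. As $\sigma_e\le2\tau$, the first two bounds follow. The bound on $\int\sigma_eh_e$ comes from \eqref{gain}. For the force, we use $r_e^{-\alpha}\le\sigma_er_e^{-1-\alpha}$ where $\sigma_e\ge r_e$, and $r_e^{-\alpha}\le(\sigma_e\vee\min r_e)^{-\alpha}$ elsewhere. The last line is \eqref{dist}.

An \emph{isolated system} is a bounded number of paths $(z_l)_{l\in A}$ on $[-\tau,t]$, with $t\ge0$, $|z_l|\le U$ and $\dot x_l=v_l$, whose velocities are constant for $s\le0$ and satisfy, for $s\ge0$,
\begin{equation}\label{isolated}
v_l(s)=v_l(0)+\int_0^s\Big(E(s',x_l)+\frac1N\sum_{m\in A\setminus\{l\}}K(x_l-x_m)\Big)ds'+\xi_l(s),\qquad|\xi_l|\le2\rho .
\end{equation}

\begin{lemme}[Rigidity]\label{LEM_RIGID}
Let $z$ and $\bar z$ be two isolated systems which are tame for the same timed forest. Assume that $|x_b(t_b)-\bar x_b(t_b)|\le N^{-9}$ for every branch, and put $\Delta=\max_l|z_l(0)-\bar z_l(0)|$. Then
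\[
\max_{l,s}\big|(z_l-\bar z_l)(s)-(z_l-\bar z_l)(0)\big|\lesssim\vartheta\Delta+\rho,\qquad\sum_{e\ {\rm internal}}\frac1N\int_0^t|K(x_e)-K(\bar x_e)|\lesssim\Delta+\rho .
\]
\end{lemme}

\begin{proof}
Let $V=\max_{l,s}|z_l(s)-\bar z_l(s)|$. For $s>0$ we have $|K(x_e)-K(\bar x_e)|\lesssim N(h_e+\bar h_e)|x_e-\bar x_e|$. By \eqref{lock}, \eqref{tame1} and $w_e\le N^5$, an internal pair contributes $O(\delta V+N^{-4})$ to the difference of the equations \eqref{isolated}. Any other pair contributes $O(\vartheta V)$. The field and the transport of positions contribute $O(\tau V)$. The first quantity in the statement is thus $\lesssim\vartheta V+\rho$. Hence $V\lesssim\Delta+\rho$, and both estimates follow.
\end{proof}

We can now define $\cN$. Consider the tame isolated systems with at most $k$ particles. Round the horizon down and round the times $t_b$ to $N^{-10}\mathbb Z$; this at most doubles the bounds \eqref{tame}. Sort the systems according to their horizon, their timed forest, and the cubes of side $N^{-10}$ containing the $x_b(t_b)$ and the $z_l(0)$. There are $N^{O(1)}$ classes. We pick one system in each class and put its position paths in $\cN$, extended as constants beyond the horizon. This is done for each $t_0$ and does not involve the sample. By Lemma \ref{LEM_RIGID}, every position path of a tame isolated system with at most $k$ particles is within $O(\rho)$, on $[0,t]$, of a curve of $\cN$.

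\subsection{A control functional for the whole system}
For a set $B$ of pairs, let $\nu_B=\sum_{e\in B}\nu_e$ and $\beta_B=\min_u\int|s-u|\,\nu_B(ds)$. For labels $i,l,m$, put
\[
d_m=\max_jq_{mj},\qquad\Xi_l=\sum_{m\ne l}\Big(1\wedge\frac{(1+d_m^2)w_{lm}}\vartheta\Big),
\]
\[
X^n_{il}(s)=\sum\ \int_{t\ge s_1\ge\dots\ge s_n\ge s_{n+1}=s}\ \prod_{j=1}^nh_{e_j}(s_j)(s_j-s_{j+1})\,ds_j,\qquad X^n=\sum_{i,l}X_{il}^n(-\tau).
\]
The first sum in the last line runs over the \emph{chains} $i=l_0,e_1,l_1,\dots,e_n,l_n=l$ with $l_{j-1},l_j\in e_j$, and $X^0_{il}=\ind_{i=l}$. We define $Q=\max(Q_1,Q_2,Q_3,Q_4)$, where
\begin{align*}
Q_1&=4\max_{\text{trees with $k$ edges}}\ \min_{e\text{ in the tree}}\Big(\frac{w_e}\vartheta\vee q_e\Big),&
Q_2&=\max_{B\text{ a single pair or a cycle}}\Big(\frac{\beta_B}\Theta\wedge\min_{e\in B}\frac{w_e}\vartheta\Big),\\
Q_3&=\frac{\max_l\Xi_l}{k(k+1)},&
Q_4&=N^{-a}\sum_{n\le k}L^nX^n .
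\end{align*}
Along a history, $Q$ is a continuous nondecreasing function of the horizon, and $Q(-\tau)<1$. Let
\[
t^*=\max\{t\le\tau:\ Q(t)\le2\}.
\]

Fix a horizon $t\le t^*$. The \emph{clusters} are the connected components of the graph $\{w_e\ge\vartheta\}$. The \emph{groups} are those of the graph $\{w_e\ge\vartheta\text{ or }q_e\ge1\}$. As $Q_1\le2$, each group has at most $k$ particles. A pair is \emph{heavy} if $w_e>2\vartheta$. As $Q_2\le2$,
\begin{equation}\label{heavy}
\beta_B\le2\Theta\qquad\text{if $B$ is a heavy pair or a cycle of heavy pairs.}
\end{equation}
Suppose that a heavy pair $e$ has a path made of heavy branches $b$, with $w_b\ge w_e/2$ and $\int|s-t_b|\nu_b\le\Theta'$. Then
\begin{equation}\label{cycle}
\int\sigma_e\,\nu_e\lesssim\Theta+\Theta'.
\end{equation}
Indeed, if $u$ is a minimizer for the set $B$ formed by $e$ and its path, then $w_b|t_b-u|\le2\Theta+\Theta'$ by \eqref{heavy}.

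We order the pairs by their weights $w_e$, breaking ties by a fixed rule, and equip each cluster with its maximal spanning tree. A pair of a cluster which is not a branch is then lighter than all the branches of its path. A time $t_b\in[-\tau,t]$ is \emph{admissible} for a branch $b$ if $\int|s-t_b|\nu_b\le6\Theta$. By \eqref{heavy} and the Markov inequality, the admissible times carry at least half of the mass of $\nu_b$. By \eqref{cycle}, any union of clusters is tame for any choice of admissible times. Both assertions are trivial for pairs which are not heavy.

Recall that the blocks of a graph are its bridges and its maximal $2$-connected subgraphs, and that two edges of a block lie on a common cycle. A \emph{heavy block} is a block $B$ of the graph of heavy pairs. Its heaviest pair $b$ is a branch, since otherwise the path of $b$ would consist of heavier pairs of $B$. Given admissible times, we put $w_B=w_b$ and $u_B=t_b$. Applying \eqref{heavy} to the cycles through $b$, as in the proof of \eqref{cycle}, we get
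\begin{equation}\label{block}
\int|s-u_B|\,\nu_B(ds)\lesssim\Theta .
\end{equation}

\subsection{Comparison with the mean field}

\begin{lemme}\label{LEM_NOISE}
Let $Z(0)\in\supp g$ and $0\le t\le t^*$. Then any union of a bounded number of groups is an isolated system on $[-\tau,t]$. Moreover, \eqref{stepgood} holds up to time $t$.
\end{lemme}

\begin{proof}
Define $\xi_l$ by \eqref{isolated}, with $A$ the group of $l$. Let $[0,s_0]$ be the largest subinterval of $[0,t]$ on which $|\xi_l|\le\rho$ and $|z_l|\le U$ for all $l$. We show that both bounds improve strictly, so that $s_0=t$.

Up to time $s_0$ each group is a tame isolated system. Let $Y_m$ be given by Proposition \ref{PROP_REF}(d). From \eqref{tame1}, the definition of $d_m$ and the Gronwall lemma,
\begin{equation}\label{dev}
|z_m-Y_m|\lesssim\rho+\delta\wedge(N^{-1/2}d_m).
\end{equation}
This improves the bound on $|z_m|$.

Fix $l$, and a curve $c$ of $\cN$ within $O(\rho)$ of $x_l$ on $[0,s_0]$. Call $m$ exceptional if it belongs to the group of $l$, or if its term in $\Xi_l$ equals $1$. Since $Q_3\le2$, there are $O(1)$ exceptional labels. For any other $m$, \eqref{dist} gives
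\[
r_{lm}\gtrsim\tau\wedge\big(L^{1/2}\rho(1+d_m)\big),
\]
which is much larger than the right hand side of \eqref{dev}. Thus $|c-y_m|$ is comparable to $r_{lm}$, and
\[
\frac1N\int_0^{s_0}|K(x_l-x_m)-K(c-y_m)|\lesssim w_{lm}(1+d_m)\rho,\qquad\frac1N\int_0^{s_0}|K(c-y_m)|\lesssim\frac{q_{lm}}{\sqrt N}\le\frac1{\sqrt N}.
\]
The first bounds add up to $O(\vartheta\rho)$, because $\Xi_l\lesssim1$. The second one shows that $\mathsf P$ does not modify the term $m$ in Proposition \ref{PROP_REF}(d). Each exceptional label contributes $O(N^{-1/2}\log N)$ to that sum and $O(N^{-1/2})$ to $\xi_l$. Finally $\int_0^{s_0}|E(c)-E(x_l)|\lesssim\tau\rho$. Altogether $|\xi_l|\le\rho/2$, and $s_0=t$.

Adding a bounded number of other groups to $A$ changes $\xi_l$ by $O(N^{-1/2})$, which proves the first assertion. The second one follows from \eqref{isolated}, \eqref{tame1} and \eqref{dist}.
\end{proof}

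\subsection{Two quantities attached to a cluster}
In the rest of this section the horizon is $t^*$, unless another one is indicated. For a cluster $C$ with admissible times, let
\[
\dd_C=\sum_{b\text{ branch of }C}\int\sigma_b^2\,\nu_b+\sum_{e\text{ other pair of }C}\int\sigma_e\,\nu_e .
\]
We choose the admissible times so as to minimize $\dd_C$, and we set
\[
\Pi_C=\prod_{b\text{ branch of }C}\frac{w_b}\vartheta\ge1,\qquad D_C=1+N\dd_C .
\]
Let $e$ be a pair of $C$. We apply the H\"older inequality to $r_e^{-1}=(\sigma_e^2r_e^{-3})^{1/3}\sigma_e^{-2/3}$ on $\{\sigma_e\ge N^{-2}\}$, and use $r_e\ge N^{-2}$ elsewhere. Together with the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{holder}
\int\frac{ds}{r_e}\lesssim D_C^{1/2}\log N,\qquad q_e^2\le w_e\int\frac{ds}{r_e}\lesssim\Pi_CD_C\log N .
\end{equation}

\begin{lemme}\label{LEM_DEFECT}
Let $t\le t^*$. Let $B$ be a single pair or a cycle such that $\beta_B(t)\ge\Theta$ and $\min_{e\in B}w_e(t)\ge\vartheta$, and let $C$ be the cluster containing it.
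\begin{itemize}
\item[(i)] One has $\Pi_CD_C\gtrsim N\Theta$.
\item[(ii)] Assume also that $t\ge0$ and $Z(0)\in\supp g$. There is a heavy block $B_0$ in $C$ such that
\[
\frac{1+w_{B_0}|s-u_{B_0}|}{r_e(s)}\lesssim L^{14}\,w_{B_0}D_C^{1/2},\qquad s\in[-\tau,t],
\]
for each $e\in B$ with $w_e(t)\le2\vartheta$, and for every $e\in B$ if $\beta_B(t)\le2\Theta$.
\end{itemize}
\end{lemme}

\begin{proof}
The integrals in this proof stop at $t$. Let $e_0$ be the heaviest pair of $B$ at the horizon $t$. It is heavy, since $\beta_B(t)\ge\Theta$. Let $B_0$ be its heavy block at the horizon $t^*$, and write $w=w_{B_0}$, $u=u_{B_0}$. Then $w\ge w_e(t)$ for all $e\in B$.

Both $B$ and $B_0$ lie in one block of the graph $\{w_e\ge\vartheta\}$. If $e$ is an edge of this block and not a branch, the times of its path are within $2\dd_C/\vartheta$ of each other. Any two branches of a block are linked by a sequence of such paths, consecutive ones sharing a branch. Hence
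\begin{equation}\label{span}
|s-u|\le\sigma_e(s)+O(\dd_C/\vartheta),\qquad e\in B.
\end{equation}
Using the Cauchy--Schwarz inequality for the branches, we get
\[
\Theta\le\int|s-u|\,\nu_B\lesssim(w\dd_C)^{1/2}+w\dd_C/\vartheta .
\]
Thus $w\dd_C\gtrsim\vartheta\Theta$, which gives (i).

For the pairs considered in (ii), we have $\int|s-u|\nu_e\lesssim\Theta$. This is clear if $w_e(t)\le2\vartheta$. If $\beta_B(t)\le2\Theta$, with minimizer $u'$, it holds because $w_{e_0}(t)|u-u'|\lesssim\Theta$ by \eqref{block}. With \eqref{span}, we obtain $\int|s-u|^2\nu_e\lesssim\dd_C\Theta/\vartheta$. Then \eqref{local} gives $|s-u|/r_e(s)\lesssim L^{14}D_C^{1/2}$. Finally, by \eqref{dist} and $w\dd_C\gtrsim1$, we have $1/r_e(s)\lesssim(Nw)^{1/2}\lesssim wD_C^{1/2}$.
\end{proof}

\subsection{The derivative of the flow}
Let $Z(0)\in\supp g$ and $0\le t\le t^*$, and regard the history as a function of $Z(t)$. Iterating the linearized equation backward from time $t$ gives
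\begin{equation}\label{response}
\Big|\frac{\partial x_l(s)}{\partial z_i(t)}\Big|\lesssim\sum_{n\ge0}X_{il}^n(s),\qquad s\in[-\tau,t].
\end{equation}
Cutting a chain in two shows that $X^{n+n'}\le X^nX^{n'}$. Since $Q_4\le2$, we have $X^k\le2N^{-a-20}$, and therefore
\begin{equation}\label{tail}
\sum_{n\ge0}X^n\lesssim N^a,\qquad\sum_{n>k}X^n\lesssim N^{-20}.
\end{equation}

A \emph{skeleton} from $i$ is a sequence $\sk$ of at most $k$ pairs which are not heavy, each of which has an end in the cluster of $i$ or in a cluster touched by an earlier pair. We denote by $\mathcal C(\sk)$ the set of clusters touched by $i$ or by these pairs, and we put $w_\sk=\prod_{e\in\sk}w_e$. As $\Xi_l\lesssim1$ for all $l$, the sum of $w_\sk$ over the skeletons from $i$ is $O(1)$.

\begin{lemme}\label{LEM_CHAIN}
If $Z(0)\in\supp g$ and $t^*\ge0$, then
\[
\sum_{n\le k}L^nX^n_{il}(s)\lesssim\sum_\sk w_\sk\prod_B\big(1+Lw_B|s-u_B|\big).
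\]
The sum runs over the skeletons from $i$ such that $l$ lies in a cluster of $\mathcal C(\sk)$. The product runs over the heavy blocks of these clusters, and it is $\lesssim\prod_{C\in\mathcal C(\sk)}\Pi_C$.
\end{lemme}

\begin{proof}
The pairs of a chain which are not heavy form a skeleton. Up to $2^k$ choices, a chain and its times are determined by this skeleton with its times, and by the ordered list of visits to each heavy block. A step $e$ of the skeleton contributes at most $2\tau L\int h_e\lesssim w_e$.

For a visit to a block $B$, we bound $s_j-s_{j+1}$ by the time separating it from the next visit to $B$ in the chain, or from $s$ if there is none. The integral then factorizes over the blocks. With $h=L\sum_{e\in B}h_e$, the factor for $n\ge1$ visits to $B$ is
\[
I_n=\int_{s_1\ge\dots\ge s_n\ge s_{n+1}=s}\ \prod_{j=1}^nh(s_j)(s_j-s_{j+1})\,ds_j .
\]
By \eqref{block} and \eqref{gain}, $\int|s'-u_B|h(s')\,ds'\le\delta$. Put $\lambda_j=|s_j-u_B|$, and suppose that exactly $p$ of $s_1,\dots,s_n$ exceed $u_B$. For $j<n$, the gap $s_j-s_{j+1}$ is at most $\lambda_j$ if $j<p$, at most $\lambda_p+\lambda_{p+1}$ if $j=p$, and at most $\lambda_{j+1}$ if $j>p$. The last gap is at most $|s-u_B|+\lambda_n\ind_{p=n}$. No $\lambda_j$ occurs twice, so
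\[
I_n\lesssim(n+1)\,\delta^{n-1}\big(\delta+Lw_B|s-u_B|\big).
\]
Summing over $n$ gives the estimate. The last assertion holds because distinct blocks have distinct heaviest branches.
\end{proof}

\section{Proof of Theorem \ref{THM}}\label{sec_proof}

Until Section \ref{sec_end}, $\P$ and $\E$ refer to the sub-probability measure $g(Z)\,dZ$ for $Z(0)$.

\subsection{A volume estimate at several times}
Fix $t\in[0,\tau]$, a set $A$ of $n=O(1)$ labels, and a timed forest $\cT$ on $A$ with $|\cT|$ branches. Let $\mathbf y=(x_b(t_b))_{b\in\cT}$. We complete $\mathbf y$ by a vector $\mathbf o$ of $2n-|\cT|$ observables of the form
\[
\sum_{l\in A}\Big(\int x_l\,d\mu_l+\int v_l\,d\mu_l'\Big),
\]
where $\mu_l,\mu'_l$ are deterministic signed measures on $[-\tau,t]$ with total variation $O(1)$. Replacing every $z_l(s)$ by $z_l(0)$ turns $(\mathbf y,\mathbf o)$ into a linear function of $(z_l(0))_{l\in A}$. We assume that this linear map has an inverse of norm $O(1)$.

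\begin{prop}\label{PROP_VOL}
Let $\cE$ be the event that $Q(t)\le2$, that $A$ is a union of groups and is tame for $\cT$ at the horizon $t$, that $\mathbf y$ lies in a given cube $I$ of side $N^{-10}$, and that $\mathbf o$ lies in a given cube $I'$ of side $\rho$. Then $\P(\cE)\lesssim|I|\,|I'|$.
\end{prop}

\begin{proof}
We view $\cE$ as a subset of $\supp g$ and fix one history $\bar Z$ in it. Let $Z\in\cE$. By Lemmas \ref{LEM_NOISE} and \ref{LEM_RIGID} and the assumption on $(\mathbf y,\mathbf o)$, the distance $\Delta$ between the initial states of $A$ in $Z$ and $\bar Z$ satisfies $\Delta\lesssim\vartheta\Delta+\rho$. Hence
\begin{equation}\label{cell}
\max_{l\in A}|z_l(0)-\bar z_l(0)|+\sum_{e\subset A\text{ internal}}\frac1N\int_0^t|K(x_e)-K(\bar x_e)|\lesssim\rho .
\end{equation}
We are going to deform $Z$ so as to spread $\mathbf y$ over a ball of radius $\rho$.

\smallskip
\noindent\textit{Step 1: a timed forest on the other particles.} We choose it at random, so that its law depends regularly on the history. Put $\ell=\log^2N$. For each pair $e$ disjoint from $A$, let $\bar t_e=w_e^{-1}\int s\,\nu_e(ds)$ and
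\[
\hat w_e=w_e\exp(\zeta_e/\ell),\qquad\hat t_e=\bar t_e+\zeta_e'\Theta/w_e,
\]
where all the $\zeta_e,\zeta'_e$ are independent with density $\frac12\exp(-|\cdot|)$. The \emph{mark} of $e$ is $(\hat w_e,\hat t_e)$ if $\hat w_e>4\vartheta$, and is empty otherwise. Let $\pi(\omega\,|\,Z)$ be the density of the collection $\omega$ of marks. The reference measure for one mark is the Lebesgue measure plus a unit mass at the empty mark.

From $\omega$ we build the maximal spanning forest of the marked pairs for the weights $\hat w_e$, and we give each branch the time $\hat t_e$ projected onto $[-\tau,t]$. Together with $\cT$, this is a timed forest $\cT_\omega$ on all $N$ labels which depends only on $\omega$.

With probability at least $1/2$, all the $|\zeta_e|$ and $|\zeta'_e|$ are at most $\ell/10$. We call the resulting $\omega$ typical for $Z$. In that case marked pairs are heavy, so the trees have bounded size, and unmarked pairs have $w_e\le5\vartheta$. A marked pair satisfies $\int|s-\bar t_e|\nu_e\le4\Theta$ by \eqref{heavy}. Thus \eqref{cycle} applies with $\Theta'=O(\ell\Theta)$, and the whole system is tame for $\cT_\omega$. From here on, \emph{internal} refers to $\cT_\omega$. Since $\Xi_l\lesssim1$,
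\begin{equation}\label{weaksum}
\sum_{e\ni l,\ e\text{ not internal}}w_e\lesssim\vartheta\qquad\text{for every }l .
\end{equation}

\smallskip
\noindent\textit{Step 2: the deformation.} Fix $\omega$ typical for $Z$, and $\theta=(\theta_b)_{b\in\cT}$ with $|\theta_b|\le\rho$. For $\lambda\in[0,2]$ we modify the equations on $[0,t]$. For each internal pair of $A$, we replace $K(x_e(s))$ by
\[
(1-\lambda)_+\,K(x_e(s))+(\lambda\wedge1)\,K(\bar x_e(s)).
\]
For $\lambda\ge1$ these forces are thus given functions of time. The other internal pairs, and those of $A$ when $\lambda<1$, are called \emph{active}.

Choose a root in each tree of $\cT_\omega$. We keep all the initial velocities and the initial positions of the roots fixed. The remaining initial positions form a vector $\mathbf x$. Let $\mathbf Y_\lambda(\mathbf x)$ be the vector of the $x_b(t_b)$, $b\in\cT_\omega$, for the modified equations. It has the same dimension as $\mathbf x$. Put $M_\lambda=\partial\mathbf Y_\lambda/\partial\mathbf x$. Starting from $Z$, we solve
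\begin{equation}\label{path}
\mathbf Y_\lambda(\mathbf x_\lambda)=\mathbf Y_0(\mathbf x_0)+(\lambda-1)_+\theta,
\end{equation}
where $\theta$ is extended by zero outside $\cT$.

We argue by continuity. Assume that, up to the current value of $\lambda$, one has $|z_l|\le2U$, and that the functions $r_e$ have changed by less than one percent for all active pairs and all pairs which are not internal. Then \eqref{tame1} and \eqref{weaksum} still hold for these pairs.

Let $(u_l)$ solve the linearized equations with additional forces $\varphi_l$, which may be measures in time. Suppose that $\dot u_l(0)=0$ for all $l$, that $u_l(0)=0$ at the roots, and that $u_b(t_b)=0$ for the active branches. Write $\mathsf u_l=\|u_l\|_\infty$ and $\mathsf v_l=\|\dot u_l\|_\infty$. By \eqref{lock}, \eqref{tame1} and \eqref{weaksum},
\[
\sum_l\mathsf u_l\lesssim\sum_b|u_b(t_b)|+\tau\sum_l\mathsf v_l,\qquad\sum_l\mathsf v_l\lesssim\sum_l\|\varphi_l\|_{\rm TV}+\delta\sum_l\mathsf v_l+\vartheta\sum_l\mathsf u_l .
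\]
Consequently,
\begin{equation}\label{linear}
\sum_l(\mathsf u_l+\mathsf v_l)\lesssim\sum_b|u_b(t_b)|+\sum_l\|\varphi_l\|_{\rm TV}.
\end{equation}
In particular $M_\lambda$ is invertible, and \eqref{path} is an ordinary differential equation for $\mathbf x_\lambda$.

We apply \eqref{linear} to the derivative $u_l=\partial_\lambda x_l$ along the deformation. For $\lambda>1$ the right hand side is $O(\rho)$. For $\lambda<1$ the additional forces are $\pm N^{-1}(K(\bar x_e)-K(x_e))$, for the internal pairs of $A$. By \eqref{cell}, \eqref{lock} and \eqref{tame1}, their norm is $O(\rho+\delta V)$, where $V$ is the largest change of velocity accumulated so far. The Gronwall lemma gives
\begin{equation}\label{ell1}
\sum_l(\mathsf u_l+\mathsf v_l)\lesssim\rho .
\end{equation}
Let $\varepsilon_e=\sup_s|u_e(s)|/r_e(s)$. By \eqref{lock} and \eqref{tame1},
\begin{equation}\label{relative}
\varepsilon_e\lesssim\frac{L^{-36}}\rho\sum_{l\text{ in the tree of }e}\mathsf v_l\quad(e\text{ active}),\qquad\varepsilon_{lm}\lesssim\frac{\mathsf u_l+\mathsf u_m}{L^{1/2}\rho}\quad(\{l,m\}\text{ not internal}).
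\end{equation}
All these rates are $O(L^{-1/2})$. The continuity argument therefore closes, and the deformation reaches $\lambda=2$. Let $Z'$ be the resulting initial configuration. For fixed $\omega$ and $\theta$, the map $Z(0)\mapsto Z'$ is injective, because it is the flow of a locally Lipschitz vector field on the open set where $\det M_\lambda\neq0$.

\smallskip
\noindent\textit{Step 3: the Jacobian.} By \eqref{path}, the Jacobian of this map is $\det M_0(\mathbf x_0)/\det M_2(\mathbf x_2)$. Let $H(s)$ be the matrix of the linearized forces, and let $S(s)=\partial(x_1,\dots,x_N)(s)/\partial\mathbf x$. Let $P(s)$ be the linear response of $\mathbf Y_\lambda$ to an impulse at time $s$, the initial data being fixed. By the Duhamel formula,
\[
\frac d{d\lambda}\log|\det M_\lambda|=\int_0^t\operatorname{tr}\Big(\frac{dH(s)}{d\lambda}\,S(s)M_\lambda^{-1}P(s)\Big)ds .
\]
An impulse at time $s$ does not change the positions at time $s$. Hence $-S(s)M_\lambda^{-1}P(s)$ maps an impulse to $u(s)$, where $u$ is the linearized solution with this impulse and with $u_b(t_b)=0$ for all $b$. For an impulse of unit size on a pair $e$, \eqref{linear} gives $|u_e(s)|\lesssim1$. If $e$ is internal, \eqref{lock} improves this to $|u_e(s)|\lesssim\sigma_e(s)$.

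The matrix $H$ is a sum over the pairs, and the term $e$ only involves the relative coordinate of $e$. By the bound on $\nabla^2K$ in \eqref{hypK}, we obtain
\[
\Big|\frac d{d\lambda}\log|\det M_\lambda|\Big|\lesssim\ind_{\lambda<1}\sum_{e\subset A\text{ internal}}\int\sigma_eh_e+\sum_{e\text{ active}}\varepsilon_e\int\sigma_eh_e+\sum_{e\text{ not internal}}\varepsilon_ew_e .
\]
This is $O(1)$ by \eqref{tame1}, \eqref{weaksum}, \eqref{ell1} and \eqref{relative}. So the Jacobian is bounded above and below.

\smallskip
\noindent\textit{Step 4: comparison of the densities.} By \eqref{ell1} and Proposition \ref{PROP_REF}(b), $g(Z(0))\le G(Z(0))\lesssim G(Z')$. Let $\pi'(\omega\,|\,Z')$ be the density of the marks built from the history of $Z'$ for the equations with $\lambda=2$. We claim that $\pi(\omega\,|\,Z)\lesssim\pi'(\omega\,|\,Z')$.

A pair with $w_e<\vartheta$ for $Z$ has an empty mark, and this has probability $1-O(N^{-3})$ in both histories. For any other pair, the logarithm of the density of its mark varies at rate $O(\ell\varepsilon_e)$. Here we use that $\log w_e$ varies at rate $O(\varepsilon_e)$ and, for a marked pair, that $\bar t_e$ varies at rate $O(\varepsilon_e\Theta/w_e)$. Each particle belongs to at most $k$ pairs with $w_e\ge\vartheta$. By \eqref{ell1} and \eqref{relative}, the sum of the rates is $O(\ell L^{-1/2})$, which proves the claim.

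\smallskip
\noindent\textit{Step 5: conclusion.} By \eqref{cell} and \eqref{ell1}, $Z'$ belongs to the set $\mathcal B$ of points at distance $O(\rho)$ from $\supp g$ such that $|z'_l-\bar z_l(0)|\lesssim\rho$ for $l\in A$. Let $\mathbf y'(Z')$ be the value of $\mathbf y$ for the equations with $\lambda=2$. This function does not depend on $\omega$ or $\theta$. We change variables for each fixed $\omega$, and then integrate $\pi'$ over $\omega$:
\[
\P(\cE)\le2\iint_{Z\in\cE,\ \omega\text{ typical}}g(Z)\,\pi(\omega\,|\,Z)\,dZ\,d\omega\lesssim\int_{\mathcal B}G(Z')\,\ind_{\mathbf y'(Z')\in I+\theta}\,dZ' .
\]
Averaging over $\theta$ and using Proposition \ref{PROP_REF}(b), we get $\P(\cE)\lesssim|I|\,\rho^{-3|\cT|}\rho^{6n}=|I|\,|I'|$.
\end{proof}

\subsection{Counting trees of clusters}
We return to the horizon $t^*$. For a pair $e$, let
\[
\varsigma_e=\int\frac{\ind_{|x_e||v_e|\le2R}}{r_e}\,ds,\qquad\Omega_e=\frac{w_e}\vartheta+q_e^2+\varsigma_e .
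\]
A \emph{structure} is a set of clusters, together with pairs, called \emph{links}, which join these clusters in a tree. Its \emph{value} is the product of $\Pi_CD_C$ over its clusters and of $\Omega_e$ over its links.

\begin{lemme}\label{LEM_COUNT}
For each fixed $n\ge1$, the sum of the values of the structures with $n$ particles has expectation $\lesssim N(\tau L^{10})^{\lfloor n/2\rfloor}$.
\end{lemme}

\begin{proof}
A structure can be completed into a union of groups by adding clusters through links with $q_e\ge1$. This does not decrease its value, it multiplies its size by at most $k$, and each completed structure arises $O(1)$ times. We may therefore restrict to structures whose set $A$ of particles is a union of groups. Up to $O(N^n)$ choices, we fix $A$, the forest $\cT$ of the branches, and the links.

We bound $\Pi_CD_C$ by integrating $D_C$ over admissible times against the measures $2\vartheta^{-1}\nu_b(dt_b)$. We then expand each $D_C$ and each $\Omega_e$ into its terms, and write every term as a time integral. For fixed values of all the times, we choose the observables $\mathbf o$ as follows.
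\begin{itemize}
\item We take $z_l(0)$ for one particle $l$.
\item In each cluster we take the $v_b(0)$, for all branches $b$. If the chosen term of $D_C$ involves a pair $e$ at a time $s$, we pick a branch of its path with $|s-t_b|=\sigma_e(s)$, and replace the corresponding observable by
\[
o_e=\frac1{\sigma_e(s)}\Big(x_e(s)-\sum_{b\text{ in the path}}\pm x_b(t_b)\Big)=\sum_{b\text{ in the path}}\frac{\pm1}{\sigma_e(s)}\int_{t_b}^sv_b .
\]
\item For a link $e$ with the term $w_e/\vartheta$ or $\varsigma_e$ at a time $s$, we take $x_e(s)$ and $v_e(s)$. For the term $q_e^2$ at times $s,s'$, we take $x_e(s)$ and $(x_e(s')-x_e(s))/(s'-s)$.
\end{itemize}
These observables are bounded. They satisfy the assumptions of Proposition \ref{PROP_VOL}, because branches and links together form a tree, and because the selected $v_b$ has coefficient $\pm1$ in the linear form associated with $o_e$.

On $\{t^*\ge0\}$ we apply that proposition, with $t$ the largest of $0$ and the fixed times. By \eqref{tame1}, we may replace $r_e$ by $r_e+\rho$ for links, and by $r_e+\rho\sigma_e$ in the terms of $D_C$. We also replace $2R$ by a larger multiple of $R$ in $\varsigma_e$. The sum over the cubes $I\times I'$ is then bounded by the Lebesgue integral in $(\mathbf y,\mathbf o)$ over a bounded set. On $\{t^*<0\}$ the same bound holds for a simpler reason. The motion is free, so $(\mathbf y,\mathbf o)$ is a linear function of $(z_l(0))_{l\in A}$ with bounded inverse, and it has a bounded density by Proposition \ref{PROP_REF}(c).

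It remains to integrate. A branch, or a link with the term $w_e/\vartheta$, gives $O(\tau\log N/(N\vartheta))$. The term $\varsigma_e$ gives $O(\tau R^2)$. For the term $q_e^2$, with $x=x_e(s)$, we first integrate the difference quotient and obtain
\[
\frac1N\int\frac{dx\,ds\,ds'}{(|x|+N^{-2})^2\,(|x|+|s-s'|+N^{-2})^2}\lesssim\frac{\tau\log N}N .
\]
Each of the $n-1$ branches and links thus gives a factor $O(\tau L^4/N)$.

A nontrivial term of $D_C$ has the form $\int\sigma_e^jr_e^{-3}ds$, and it is integrated before the branches of $C$. The integral in $o_e$ is $\lesssim(\sigma_e+N^{-2})^{j-3}\log N$. If $j=2$, the integral in $s$ is $O(\log^2N)$. If $j=1$, the path of $e$ contains two branches $b,b'$, and the integral in $s$ is $\lesssim\log N/(|t_b-t_{b'}|+N^{-2})$. The integration in $t_b$ then gives $\log N$ in place of $\tau$.

So at most one factor $\tau$ is lost per cluster, and only in clusters with at least two branches. At least $\lfloor n/2\rfloor$ factors $\tau$ remain, and the total is $\lesssim N L^{5(n-1)}\tau^{\lfloor n/2\rfloor}$.
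\end{proof}

\begin{lemme}\label{LEM_BAD}
One has $\P(Q_2(t^*)\ge1)\lesssim\tau L^{-15}$, and $\P(Q_j(t^*)\ge1)\lesssim N^{-a-18}$ for $j=1,3,4$.
\end{lemme}

\begin{proof}
Recall that $\tau L^{10}\approx L^{-90}$ and $L^k\ge N^{2a+20}$.

If $Q_1\ge1$, there is a tree with $k$ edges, all of which have $\Omega_e\gtrsim1$. The clusters meeting it form a structure with value $\gtrsim1$ and with between $k+1$ and $k(k+1)$ particles. We conclude by Lemma \ref{LEM_COUNT}.

If $Q_2\ge1$, Lemma \ref{LEM_DEFECT}(i) gives a cluster with at least two particles and with value $\gtrsim N\Theta$. This has probability $\lesssim\tau L^{10}/\Theta=\tau L^{-15}$.

If $Q_3\ge1$, then $\Xi_l\ge k(k+1)$ for some $l$, while each group contributes at most $k$ to $\Xi_l$. Hence
\[
\sum_{m_1,\dots,m_k}\ \prod_{j=1}^k(1+d_{m_j}^2)\frac{w_{lm_j}}\vartheta\ge1,
\]
where $l,m_1,\dots,m_k$ lie in distinct groups. We take the pairs $\{l,m_j\}$ as links. If $d_{m_j}>1$, then $d_{m_j}=q_e$ for a pair $e$ in the group of $m_j$. Either $e$ lies in a cluster and we use \eqref{holder}, or we take $e$ as a further link. The sum is thus bounded by $O(\log^kN)$ times a sum of values of structures of bounded size with at least $k+1$ particles. Lemma \ref{LEM_COUNT} applies again.

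Finally, $Q_4<1$ if $t^*<0$. If $t^*\ge0$, let $p=1+\kappa/6$. Lemma \ref{LEM_CHAIN} and the H\"older inequality give
\[
(N^aQ_4)^p\lesssim N^{p-1}\sum_i\ \sum_{\sk\text{ from }i}w_\sk\prod_{C\in\mathcal C(\sk)}\Pi_C^p .
\]
A skeleton defines a structure, whose links are the pairs which reach a new cluster. Its other pairs have $w_e\le1$, and each structure comes from $O(1)$ skeletons. Since $w_b/\vartheta\le N^6$, we have $\Pi_C^{p-1}\le L^{|C|-1}$. By Lemma \ref{LEM_COUNT}, the expectation is $\lesssim N^p$. Hence $\P(Q_4\ge1)\lesssim N^{p-pa}\le N^{-a-18}$.
\end{proof}

\subsection{From the close encounters to the total variation estimate}

\begin{proof}[Proof of Proposition \ref{PROP_STEP}]
By Lemma \ref{LEM_BAD}, $\P(Q(\tau)>1)\lesssim\tau L^{-15}$. With Lemma \ref{LEM_NOISE}, this gives the second assertion.

For $t\in[0,\tau]$, put $F_t=g\circ\Phi_{-t}$ and $\tilde g_t=g_{t_0+t}$. Let $\chi_t(Z)=1\wedge(2-Q(t))_+$, computed for the history which is at $Z$ at time $t$. This function is locally Lipschitz, and it is nonincreasing along the flow. Consider
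\[
\mathcal J(t)=\int\chi_t\,\frac{(F_t-\tilde g_t)_+^2}{F_t}\,dZ,\qquad\mathcal J(0)=0 .
\]
Since $F_t$ and $\tilde g_t$ have the same mass, the Cauchy--Schwarz inequality gives
\begin{equation}\label{TV}
\tfrac12\|F_t-\tilde g_t\|_{L^1}=\int(F_t-\tilde g_t)_+\le\P(Q(\tau)>1)+\mathcal J(t)^{1/2}.
\end{equation}
It is therefore enough to show that $\mathcal J(t)\lesssim L^{-2000}$.

\smallskip
\noindent\textit{Integration by parts.} Let $\{\cdot,\cdot\}_{ij}$ be the Poisson bracket in the variables $z_i,z_j$, and let $W^{\rm s}_{ij}=W^{\rm s}(z_i-z_j)$. Along the true flow $F$ is constant, while the derivative of $\tilde g$ is $N^{-1}\sum_{i<j}\{\tilde g,W_{ij}^{\rm s}\}_{ij}$. With $\Gamma=(1-\tilde g/F)_+$, we get
\[
\mathcal J'\le-\frac2N\sum_{i<j}\int\chi\Gamma\,\{\tilde g,W^{\rm s}_{ij}\}_{ij}=-\frac2N\sum_{i<j}\int W_{ij}^{\rm s}\,\{\chi\Gamma,\tilde g\}_{ij}.
\]
To justify the integration by parts, replace $\Gamma$ by the Lipschitz function $(F-\tilde g)_+/(F+\varepsilon)$; the bounds below are uniform in $\varepsilon>0$. Since $\{\tilde g,\tilde g\}_{ij}=0$,
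\[
|\{\chi\Gamma,\tilde g\}_{ij}|\lesssim\ind_{\tilde g<F}\sum_{l\in\{i,j\}}\Big(\chi\,|\nabla_{z_l}\sqrt F|+\sqrt F\,|\nabla_{z_l}\chi|\Big)\,|\nabla_{z_l}\sqrt{\tilde g}| .
\]

Put $\Lambda_i(t)=\sum_l|\partial z_l(0)/\partial z_i(t)|$. Because $v_l(0)=(x_l(0)-x_l(-\tau))/\tau$, \eqref{response} gives
\begin{equation}\label{Lambda}
\Lambda_i\lesssim\tau^{-1}\sum_{l}\sum_{n\ge0}X^n_{il}(-\tau).
\end{equation}
Next, $Q$ is obtained by taking maxima and minima of finitely many quantities: $w_e$, $q_e$, $\beta_B$, $\Xi_l$ and $Q_4$, suitably normalized. If the functions $r_e$ on which one of them depends are multiplied by $1+O(\varepsilon)$, so is that quantity. Almost everywhere, the gradient of $Q$ is that of a quantity which realizes it. By \eqref{response} and \eqref{tail}, we thus have the crude bound
\begin{equation}\label{crude}
\Lambda_i+|\nabla_{z_i}\chi|\lesssim N^{a+2}\qquad\text{where }\chi F>0 .
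\end{equation}
We now insert Proposition \ref{PROP_REF}(a), both for $\tilde g$ and for $F=g\circ\Phi_{-t}$. As $N^{-1}\sum_{i<j}|W^{\rm s}_{ij}|\lesssim N^3$, the terms containing $\varrho$ contribute $O(N^{-10})$, by \eqref{crude} and the Cauchy--Schwarz inequality. Therefore
\begin{equation}\label{J}
\mathcal J(t)\lesssim N^{-10}+\frac{L^2}N\,\E\bigg[\ind_{t^*\ge0}\sum_{i\ne j}\int_0^{t^*}|W_{ij}^{\rm s}|\,\big(\Lambda_i+|\nabla_{z_i}\chi|\big)\,dt'\bigg].
\end{equation}

\smallskip
\noindent\textit{The first moment of the derivatives.} By \eqref{crude} and Lemma \ref{LEM_BAD}, the event where one of $Q_1,Q_3,Q_4$ is at least $1$ at time $t^*$ contributes $O(N^{-10})$ to \eqref{J}. Outside this event, $\nabla\chi_{t'}\neq0$ implies $Q=Q_2\in(1,2)$ almost everywhere. This value is attained on a set $B$ to which Lemma \ref{LEM_DEFECT} applies. It is realized either by $w_e(t')/\vartheta$ for some $e\in B$, or by $\beta_B(t')/\Theta$. In both cases
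\[
|\nabla_{z_i}\chi_{t'}|\lesssim\max_e\ \sup_{s\le t'}\ \frac1{r_e(s)}\sum_{l\in e}\sum_{n\ge0}X_{il}^n(s),
\]
where $e$ ranges over the pairs covered by Lemma \ref{LEM_DEFECT}(ii). We use \eqref{tail} and Lemma \ref{LEM_CHAIN}, and we combine $1/r_e(s)$ with the factor of the block $B_0$. Treating \eqref{Lambda} in the same way, we find, uniformly in $t'\le t^*$,
\begin{equation}\label{fine}
\Lambda_i+|\nabla_{z_i}\chi|\lesssim N^{-17}+\tau^{-1}\sum_{\sk\text{ from }i}w_\sk\prod_{C\in\mathcal C(\sk)}\Pi_CD_C^{1/2}.
\end{equation}

On the support of $W^{\rm s}$ we have $|x|^2\le2R$ and $|x||v|\le2R$, and $|W^{\rm s}|\lesssim|x|^{\gamma-1}$. Thus
\[
\int_0^{t^*}|W^{\rm s}_{ij}|\,dt'\lesssim R^{\gamma/2}\varsigma_{ij}.
\]
If $i$ and $j$ lie in the same cluster $C$, then $\varsigma_{ij}\lesssim D_C^{1/2}\log N$ by \eqref{holder}. Otherwise we take $\{i,j\}$ as a first link. In both cases, we then take as links the pairs of $\sk$ which reach a new cluster. Each term of the sum in \eqref{fine}, multiplied by $\varsigma_{ij}$, is bounded in this way by $O(\log N)$ times the value of a structure of bounded size. Each structure occurs $O(1)$ times. Lemma \ref{LEM_COUNT} now yields
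\[
\mathcal J(t)\lesssim N^{-10}+L^2\tau^{-1}R^{\gamma/2}\log N\lesssim L^{-2000},
\]
since $R^{\gamma/2}=L^{\gamma-2500}$. With \eqref{TV}, this proves \eqref{step}.
\end{proof}

\subsection{Iteration in time}\label{sec_end}

\begin{proof}[Proof of Theorem \ref{THM}]
Composition with $\Phi_{-t}$ is an isometry of $L^1$, and $\|f_0^{\otimes N}-g_0\|_{L^1}\le1/N$. Summing \eqref{step} over at most $T/\tau$ steps gives
\begin{equation}\label{global}
\sup_{t\le T}\|f_0^{\otimes N}\circ\Phi_{-t}-g_t\|_{L^1}\lesssim L^{-15}.
\end{equation}

Let $\mathcal K_n$ be the operator which removes the exceptional set of Proposition \ref{PROP_STEP} for $t_0=n\tau$, and then transports by $\Phi_\tau$. It is a contraction of $L^1$, and $\|\mathcal K_ng_{n\tau}-g_{(n+1)\tau}\|_{L^1}\lesssim\tau L^{-15}$. Hence $\mathcal K_{T/\tau-1}\cdots\mathcal K_0f_0^{\otimes N}$ has mass $1-O(L^{-15})$. In other words, with probability $1-O(L^{-15})$ under $f_0^{\otimes N}$, the bounds \eqref{stepgood} hold in every step.

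On this event all distances stay above $N^{-3/2}$. The modification of $W$ is never felt, and the trajectory solves the original system \eqref{main}. Moreover,
\[
\Big|v_i(t)-v_i(0)-\int_0^tE(s,x_i(s))\,ds\Big|\lesssim\delta/\tau,\qquad t\le T,
\]
so (i) follows from the Gronwall lemma. We also get $\|F^N_t-f_0^{\otimes N}\circ\Phi_{-t}\|_{L^1}\lesssim L^{-15}$. Assertions (ii) and (iii) then follow from \eqref{global} and parts (c) and (a) of Proposition \ref{PROP_REF}.
\end{proof}

\appendix
\section{Proof of Proposition \ref{PROP_REF}}

Here $\P$ and $\E$ refer to $f_0^{\otimes N}$, so that the characteristics $Y_i$ are independent. The reference dynamics reads
\[
\dot z_i=(v_i,0)+\frac1N\sum_{j\ne i}\mathsf B(z_i-z_j),\qquad\mathsf B=(\nabla_v,-\nabla_x)(W-W^{\rm s}).
\]
Put $\mathsf n(z)=|x|+R/|z|$. On the support of $\mathsf B$ one has $|x|\approx\mathsf n(z)$ and $|z|\ge\sqrt R$. For $z$ in a bounded set, it follows that $\mathsf n(z)\gtrsim R$ and
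\begin{equation}\label{majorant}
|\mathsf B(z)|\lesssim\mathsf n(z)^{-\alpha},\qquad\sup_{|z'-z|\le4R}|\nabla\mathsf B(z')|\lesssim\mathsf n(z)^{-1-\alpha}.
\end{equation}

\medskip
\noindent\textit{Two estimates on characteristics.} Let $z=Y_i-Y_j$ and $u=|z(0)|$. As $E$ is Lipschitz, $|z(t)|\approx u$ on $[0,T]$. We can split $[0,T]$ into $O(1)$ intervals such that, on each of them, either $|x|\gtrsim u$, or some component of $x$ is monotone with speed $\gtrsim u$. This gives $\int_0^T\mathsf n(z)^{-2}dt\lesssim1/R$ if $u\ge\sqrt R$. If $u<\sqrt R$ the same bound is immediate. Hence
\begin{equation}\label{single}
\frac1N\int_0^T\mathsf n(Y_i-Y_j)^{-\alpha}\lesssim N^{-1/2},\qquad\frac1N\int_0^T\mathsf n(Y_i-Y_j)^{-1-\alpha}\lesssim N^{-\gamma/4}.
\end{equation}

Next, let $c$ be a deterministic curve with speed at most $U$. If $\sigma=|s-s'|$ is below a small constant, then, given the position of a characteristic at time $s$, the map from its velocity at time $s$ to its position at time $s'$ is bi-Lipschitz, with ratio comparable to $\sigma$. So $(y_j(s),y_j(s'))$ has a density $\lesssim\sigma^{-3}\ind_{|y-y'|\le U\sigma}$, and
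\[
\E\big[|c(s)-y_j(s)|^{-\alpha}|c(s')-y_j(s')|^{-\alpha}\big]\lesssim\int_{\R^3}|y|^{-\alpha}(|y|+\sigma)^{-\alpha}dy\lesssim\sigma^{3-2\alpha}.
\]
Since $3-2\alpha>-1$, we conclude that
\begin{equation}\label{variance}
\E\Big(\int|c(s)-y_j(s)|^{-\alpha}ds\Big)^2\lesssim1 .
\end{equation}

\medskip
\noindent\textit{A set of typical initial data.} Fix a partition of $[0,T]$ into intervals $I$ of small constant length. Let $\mathcal O$ be the set of initial data for which the inequality in (d) holds for all curves of $\cN$ and, for all $i$, $I$ and $t\le T$,
\begin{gather}
f_0(z_i(0))\ge N^{-2a-50},\qquad\frac1N\sum_{j\ne i}\int_I\mathsf n(Y_i-Y_j)^{-1-\alpha}\le C|I|,\label{O1}\\
\bigg|\int_0^t\Big(\frac1N\sum_{j\ne i}\mathsf B(Y_i-Y_j)-\big(0,E(s,y_i)\big)\Big)ds\bigg|\le N^{-1/2}\log^4N .\label{O2}
\end{gather}
The constant $C$ does not depend on the partition. The first condition in \eqref{O1} fails for some $i$ with probability $\lesssim N^{-2a-49}$. We claim that the other conditions fail with probability smaller than any power of $N$.

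This follows from the Bernstein inequality, applied conditionally on $Y_i$ in \eqref{O1} and \eqref{O2}, and from a union bound over the labels, the curves and a time grid of mesh $N^{-10}$. In \eqref{O1} the terms are nonnegative and bounded by \eqref{single}, and their sum has mean $O(|I|)$ because $1+\alpha<3$. In \eqref{O2} and in (d) the terms are $O(N^{-1/2}\log N)$, and the total variance is $O(1/N)$ by \eqref{variance}. The bias is $O(N^{-1/2})$ in both cases. For the projection $\mathsf P$ this comes from \eqref{variance}. The removal of $W^{\rm s}$ contributes
\[
\int_{|v|\le2U}\int_{|x||v|\le2R}|x|^{-\alpha}\,dx\,dv\lesssim R^{1+\gamma},
\]
and the modification of $W$ at distances below $2N^{-2}$ contributes $O(N^{-2})$. Thus $\P(\mathcal O^c)\lesssim N^{-2a-49}$.

\medskip
\noindent\textit{Stability.} Take initial data in $\mathcal O$. As long as the reference trajectory is within $2R$ of $(Y_i)$, we can use \eqref{majorant}. By \eqref{O1} and \eqref{O2}, the maximal deviation on an interval $I$ is then at most twice its value at the beginning of $I$, plus $O(N^{-1/2}\log^4N)$. So it stays below $\rho/2$ on $[0,T]$.

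The same argument applies to the linearized equations, forward or backward in time, along any reference trajectory within $2R$ of $(Y_i)$. The derivative of the flow is therefore bounded for the norm $\max_i|\cdot|$. Since $\mathsf n$ is even, it is also bounded for the norm $\sum_i|\cdot|$. By continuity, a reference trajectory which is within $O(\rho)$ of $(Y_i)$ at one time remains so on $[0,T]$. At its initial point, the choice of $\eta$ and Assumption \textbf{(F)} give $f_0^\eta(z_i)\ge L^{-1}/2$, and hence $|\nabla\log f_0(z_i)|\lesssim L$ for all $i$. As the flow preserves volume, $|\nabla_{z_i}\log G_t|\lesssim L$ along this trajectory.

\medskip
\noindent\textit{Conclusion.} Let $g_0=f_0^{\otimes N}\,(1-N\operatorname{dist}(\cdot,\mathcal O))_+^2$, and let $g_t$ be its image by the reference flow. Then (a) holds, with $\varrho_t=N\sqrt{G_t}$ on the image of $\supp g_0\setminus\mathcal O$ and $\varrho_t=0$ elsewhere. Property (d) holds with the characteristics issued from a nearby point of $\mathcal O$.

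The first part of (b) has just been proved. For the second part, a point within $O(\rho)$ of $\supp g_t$ is within $O(\rho)$ of the characteristics issued from its own preimage at time $0$. These are independent and have the bounded density $f_t$.

By (b), $g_t$ is bounded by a constant times the average of $G_t$ over the displacements of size $\rho$ of $n$ given particles. The second part of (b) then shows that the marginals of $g_t$ are bounded. Finally, by (a), the gradient of such a marginal has $L^1$ norm $O(L)$, while $f_t$ is Lipschitz. Up to a mass $1/N$, the marginal is coupled with $f_t^{\otimes n}$ at distance $O(\rho)$. Mollifying both at scale $N^{-1/4}$ bounds their $L^1$ distance by $O(LN^{-1/4})$. This proves (c).\qed

\end{document}
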